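\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Tube}{Tube}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\title{Connected components and the volume of tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

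\begin{document}
\maketitle

\begin{abstract}
The coefficients of Steiner's formula are mean Euler characteristics of random sections. We prove that, with the number of connected components in place of the Euler characteristic, the formula becomes an upper bound for the volume of a tube of any radius around any compact set. This determines the best constants in Vitushkin's tube inequality. We prove a corresponding bound in Wiener space, with no convexity or smoothness assumption. As applications, we extend the tube estimates of Basu and Lerario to definable sets, bound the suprema of Gaussian fields, and disprove a conjecture of Zhang and Kileel on covering numbers.
\end{abstract}

\noindent\emph{AMS subject classifications.} Primary 53C65, 60D05; secondary 60G60, 28A75, 14P10.\\
\emph{Key words.} Tube formula, Vitushkin variations, Wiener space, random fields, metric entropy.

\section{Introduction and motivation}

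For $A\subset\R^n$ and $\rho>0$, put $\Tube(A,\rho)=\{a+h: a\in A,\ |h|<\rho\}$. When $A$ is compact and convex, the Lebesgue measure of this set is given by \emph{Steiner's formula}
\begin{equation}\label{eq:steiner}
\lambda_n(\Tube(A,\rho))=\sum_{j=0}^n\kappa_{n-j}\,\rho^{n-j}\,\cL_j(A),
\end{equation}
where $\kappa_j$ is the volume of the unit ball of $\R^j$ and $\cL_j(A)$ is the $j$th intrinsic volume of $A$. Weyl \cite{Weyl} and Federer \cite{Federer} extended \eqref{eq:steiner} to submanifolds and to sets of positive reach, for radii below the reach. In applications the reach is often unknown or zero, and what one needs is an upper bound valid for every radius. We shall show that \eqref{eq:steiner} contains such a bound, for all compact sets and with no loss in the constants.

\subsection{Vitushkin's variations}

By Crofton's formula, $\cL_j(A)$ is a constant times the integral of the Euler characteristic $\chi(A\cap P)$ over the affine subspaces $P$ of codimension $j$. Replacing $\chi$ by the number $b_0$ of connected components gives the $j$th \emph{variation} $V_j(A)$, introduced by Vitushkin \cite{Vitushkin}. It is defined for every compact set, and it equals $\cL_j(A)$ for convex ones. The entropy theorem of Vitushkin and Ivanov \cite{Ivanov}, on which the book of Yomdin and Comte \cite{YC} is built, gives
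\begin{equation}\label{eq:vit}
\lambda_n(\Tube(A,\rho))\le C(n)\sum_{j=0}^n\rho^{n-j}\,V_j(A).
\end{equation}
The strength of \eqref{eq:vit} is that components of sections can be counted in great generality, for instance for sets definable in an o-minimal structure. Its weakness is the constant $C(n)$.

\subsection{Upper bounds for tubes}

Sharp inequalities are known for curves, through the work of Hotelling \cite{Hotelling}, Naiman \cite{Naiman} and Johnstone and Siegmund \cite{JS}, and for sets in the plane \cite{Nagy}. In higher dimensions, good constants have come from Weyl's formula with absolute values inserted in the curvature integrals. This is the route taken by B\"urgisser, Cucker and Lotz \cite{BCL} for algebraic hypersurfaces, by Lotz \cite{Lotz} for smooth complete intersections, and recently by Lezeau and Lotz \cite{LL} in the smooth Pfaffian case.

Basu and Lerario \cite{BL} reached singular algebraic sets by approximating them with smooth ones, and obtained bounds polynomial in $n$ for fixed codimension. They point out that the method of variations gives them only a constant exceeding $n!$, and that it is unclear whether their own method extends to definable sets. Zhang and Kileel \cite{ZK} improved the entropy form of \eqref{eq:vit} for sets of small dimension. They conjectured that some polynomial dependence on $n$ must remain, and asked whether it can be reduced for semialgebraic sets.

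\subsection{Our object of study: tubes around arbitrary sets}

Our starting point is the work of Taylor and Vadlamani \cite{TV} on the Gaussian measure $\mu$ of a Wiener space. For smooth $H$-convex sets satisfying exponential moment conditions, they prove a tube formula
\begin{equation}\label{eq:TV}
\mu(\Tube(A,\rho))=\sum_{j\ge0}\frac{\rho^j}{j!}\,\cM_j(A).
\end{equation}
They also show, extending the Gaussian kinematic formula of \cite{AT}, that the coefficients $\cM_j$ govern the expected Euler characteristics of excursion sets of random fields. The idea we take from them is that tube coefficients can be read from the topology of Gaussian sections, in a form from which the ambient dimension has disappeared. For nonconvex sets, as they remark, the series in \eqref{eq:TV} no longer measures the tube.

We shall count components of Gaussian sections instead. Our main result, Theorem~\ref{thm:main}, is that
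\begin{equation}\label{eq:main}
\lambda_n(\Tube(A,\rho))\le\sum_{j=0}^n\kappa_{n-j}\,\rho^{n-j}\,V_j(A)
\end{equation}
for every compact $A\subset\R^n$ and every $\rho>0$. Convex sets give equality. Theorem~\ref{thm:wiener} is the corresponding inequality for \eqref{eq:TV}.

\begin{example}[Surfaces]
Let $S$ be a compact, connected, piecewise smooth surface in $\R^3$. Then \eqref{eq:main} reads
\[
\lambda_3(\Tube(S,\rho))\le 2\rho\,\mathrm{area}(S)+\pi\rho^2V_1(S)+\tfrac43\pi\rho^3,
\]
where $V_1(S)$ is the normalized integral of the number of components of the plane sections of $S$. No curvature of $S$ enters, and $\rho$ is unrestricted.
\end{example}

The proofs rest on two observations. Cutting a set by hyperplanes raises the number of components by no more than the number of components of the cuts, so the effect of a cube, and hence of a sum of segments, can be estimated with no loss. A ball, in turn, is a limit of sums of Gaussian segments.

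Sections~\ref{sec:finite} and~\ref{sec:infinite} define the variations in finite and infinite dimensions. The two observations are made precise in Section~\ref{sec:key}, and the tube inequalities are proved in Section~\ref{sec:main}. Section~\ref{sec:app} treats definable sets, suprema of Gaussian fields and covering numbers.

\section{Preliminaries I: Variations in finite dimensions}\label{sec:finite}

For a topological space $Y$, let $b_0(Y)\in\{0,1,\dots,\infty\}$ be its number of connected components. This number is subadditive over unions, and does not increase on passing to a continuous image. Moreover,
\begin{equation}\label{eq:b0}
b_0(Y)=\sup\{N: Y\text{ has a partition into $N$ nonempty closed sets}\}.
\end{equation}
Indeed, each part of such a partition is a union of components. If there are finitely many components, they form such a partition, and otherwise every such partition can be refined.

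By \eqref{eq:b0}, the compact subsets of a metric space with $b_0\ge N$ form an open set in the Hausdorff metric. The compact sections below depend upper semicontinuously on their parameters, so the number of their components is a Borel function. For an open subset of a torus, $b_0$ is determined by which polygonal paths with rational vertices it contains. This settles all questions of measurability. We use the convention $0\cdot\infty=0$.

\begin{definition}
For a compact set $A\subset\R^n$ and a linear subspace $E$, put
\[
\beta_E(A)=\int_{E^\perp}b_0\bigl(A\cap(E+x)\bigr)\,dx .
\]
With $E$ uniformly distributed among the subspaces of dimension $n-j$, the $j$th variation is
\begin{equation}\label{eq:Vj}
V_j(A)=\binom nj\frac{\kappa_n}{\kappa_j\kappa_{n-j}}\,\E\,\beta_E(A).
\end{equation}
\end{definition}

Thus $V_0=b_0$, $V_n=\beta_{\{0\}}=\lambda_n$, and $V_j$ is homogeneous of degree $j$. For convex $A$, \eqref{eq:Vj} is Kubota's formula for $\cL_j(A)$; see \cite{Schneider}.

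We shall need \eqref{eq:Vj} in Gaussian form. Let $g_1,g_2,\dots$ be independent standard Gaussian vectors in $\R^n$, and write $|g_1\wedge\dots\wedge g_j|$ for the volume of the parallelepiped spanned by the first $j\le n$ of them. By rotation invariance, their span is uniformly distributed and independent of this volume. The volume is a product of independent chi variables with $n,\dots,n-j+1$ degrees of freedom, and $\E\chi_m=m\kappa_m/(\sqrt{2\pi}\,\kappa_{m-1})$. Hence
\begin{equation}\label{eq:wedge}
\E\,|g_1\wedge\dots\wedge g_j|=(2\pi)^{-j/2}\frac{n!\,\kappa_n}{(n-j)!\,\kappa_{n-j}}\le n^{j/2},
\end{equation}
the inequality being a consequence of $\E\chi_m\le\sqrt n$. Combining this with \eqref{eq:Vj} gives
\begin{equation}\label{eq:gaussV}
\E\bigl[\,|g_1\wedge\dots\wedge g_j|\;\beta_{\spn(g_1,\dots,g_j)}(A)\bigr]=(2\pi)^{-j/2}\,j!\,\kappa_j\,V_{n-j}(A).
\end{equation}

\section{Preliminaries II: Variations in infinite dimensions}\label{sec:infinite}

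The kinematic formula of \cite{AT,TV} involves two kinds of coefficients, one for the parameter space of a field and one for the set that the field is required to hit. Each has a variation attached to it.

\subsection{The parameter space}

Let $f$ be a centered Gaussian field with continuous paths on a compact metric space $M$. Write $F_j=(f^1,\dots,f^j)$ for a vector of $j$ independent copies of $f$.

\begin{definition}
Put $V_0(f)=b_0(M)$ and, for $j\ge1$,
\[
V_j(f)=\frac{(2\pi)^{j/2}}{j!\,\kappa_j}\int_{\R^j}\E\,b_0\bigl(F_j^{-1}(y)\bigr)\,dy .
\]
\end{definition}

If $M=A\subset\R^n$ and $f(a)=\langle g_1,a\rangle$, a linear change of variables and \eqref{eq:wedge} show that $V_j(f)=V_j(A)$. If $M$ is an $m$-dimensional manifold and $f$ is $C^1$, then $V_j(f)=0$ for $j>m$. By the area formula, $V_m(f)$ is then the volume of $M$ in the metric induced by $f$.

\subsection{Subsets of Wiener space}

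Let $(X,H,\mu)$ be an abstract Wiener space, with Cameron--Martin norm $|\cdot|$. This includes the case $X=H=\R^n$, where $\mu$ is the standard Gaussian measure $\gamma_n$. Tubes in $X$ are formed with vectors $h\in H$.

Let $(\omega_\sigma)$ be independent elements of $X$ with law $\mu$, indexed by the finite sets $\sigma$ of positive integers. On the torus $\T^r=(\R/2\pi\mathbb Z)^r$, define
\begin{equation}\label{eq:field}
W_r(s)=\sum_{\sigma\subset[r]}\omega_\sigma\prod_{i\in\sigma}\sin s_i\prod_{i\in[r]\setminus\sigma}\cos s_i,\qquad [r]=\{1,\dots,r\}.
\end{equation}
The covariance of this field is that of $\mu$ multiplied by $\prod_i\cos(s_i-s_i')$. Therefore $W_r$ is stationary, and its restriction to any translate of a $j$-dimensional coordinate subtorus has the law of $W_j$.

\begin{definition}
A set $A\subset X$ is \emph{admissible} if it is open, or if $X=\R^n$ and it is closed. Its $j$th \emph{Gaussian variation} is
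\[
\cV_j(A)=(2\pi)^{-j/2}\,\E\,b_0\bigl(W_j^{-1}(A)\bigr).
\]
\end{definition}

In particular, $\cV_0(A)=\mu(A)$. To explain the normalization, note that on a flat torus only the top term of the Gaussian kinematic formula survives. That formula then formally reads $\cM_j(A)=(2\pi)^{-j/2}\,\E\,\chi(W_j^{-1}(A))$. We shall not use this identity.

\section{Key ingredients for a tube inequality}\label{sec:key}

We proceed in three steps. We first bound the number of components produced by cutting a set. We then apply this bound to the sum of a set and finitely many segments. Finally, we show that the field \eqref{eq:field} maps a small cube onto an approximate ball.

\subsection{Cutting a set}

The next lemma is an elementary form of the Mayer--Vietoris inequality in degree zero. Counting cells by cutting is a classical device; see Warren \cite{Warren}, and Friedland and Yomdin \cite{FY} for cubical grids.

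\begin{lemma}\label{lem:cut}
If a topological space $Y$ is the union of closed sets $Y_1,\dots,Y_L$, then
\[
\sum_i b_0(Y_i)\le b_0(Y)+\sum_{i<k}b_0(Y_i\cap Y_k).
\]
\end{lemma}

\begin{proof}
Partition each $Y_i$ into finitely many nonempty closed sets. Form a graph with one vertex for each part of each partition, two vertices being joined when the parts intersect. The edges between parts of $Y_i$ and parts of $Y_k$ give a partition of $Y_i\cap Y_k$ into nonempty closed sets, so there are at most $b_0(Y_i\cap Y_k)$ of them. Taking the union of the parts in each component of the graph gives a partition of $Y$ into nonempty closed sets, so the graph has at most $b_0(Y)$ components. In a finite graph, the number of vertices is at most the number of components plus the number of edges. The lemma now follows from \eqref{eq:b0}.
\end{proof}

\begin{cor}\label{cor:torus}
Let $A$ be admissible, let $L\ge3$ be an integer, and put $Q=[-\pi/L,\pi/L]^r$. Then
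\[
\Prob\bigl(W_r(Q)\cap A\ne\emptyset\bigr)\le\sum_{j=0}^r\binom rj L^{-j}\,\E\,b_0\bigl(W_j^{-1}(A)\bigr).
\]
\end{cor}

\begin{proof}
Divide the circle into closed arcs $J_1,\dots,J_L$ of equal length, with endpoints $p_1,\dots,p_L$. For every $Y\subset\T^r$ and every coordinate $i$, Lemma~\ref{lem:cut} gives
\[
\sum_k b_0(Y\cap\{s_i\in J_k\})\le b_0(Y)+\sum_k b_0(Y\cap\{s_i=p_k\}).
\]
Apply this to the $r$ coordinates in turn. The number of the $L^r$ cubes of the grid that meet $Y$ is then at most $\sum_T b_0(Y\cap T)$. Here $T$ runs over all products in which each factor is either the whole circle or one of the points $p_k$. There are $\binom rjL^{r-j}$ such products of dimension $j$. Take $Y=W_r^{-1}(A)$, take expectations using stationarity, and divide by $L^r$.
\end{proof}

\subsection{Adding segments}

Let $\pi_E$ denote the orthogonal projection onto $E^\perp$.

\begin{lemma}\label{lem:segment}
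For a compact set $A\subset\R^n$, a linear subspace $E$ and a vector $v$,
\[
\beta_E\bigl(A+[0,v]\bigr)\le\beta_E(A)+|\pi_Ev|\;\beta_{E+\R v}(A).
\]
\end{lemma}

\begin{proof}
If $v\in E$, each section of $A+[0,v]$ is a continuous image of the product of the corresponding section of $A$ with an interval, and the claim follows.

Otherwise, put $\ell=|\pi_Ev|$, $e=\pi_Ev/\ell$ and $E'=E+\R v$. For $x\in E'^\perp$ and $a\in\R$, consider the slab and the section
\[
S(x,a)=A\cap\bigl(E+x+[a-\ell,a]\,e\bigr),\qquad C(x,a)=A\cap(E+x+ae).
\]
The set $(A+[0,v])\cap(E+x+ae)$ is the image of $S(x,a)$ under the continuous map $z\mapsto z+\ell^{-1}(a-\langle z,e\rangle)v$. It therefore has at most $b_0(S(x,a))$ components.

For fixed $x$ and $a$, the closed sets $S(x,a+k\ell)$, $k\in\mathbb Z$, cover $A\cap(E'+x)$, and only finitely many are nonempty. Consecutive ones meet in the sets $C(x,a+k\ell)$, and all other pairs are disjoint. By Lemma~\ref{lem:cut},
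\[
\sum_k b_0\bigl(S(x,a+k\ell)\bigr)\le b_0\bigl(A\cap(E'+x)\bigr)+\sum_k b_0\bigl(C(x,a+k\ell)\bigr).
\]
Integrating over $a\in[0,\ell)$ and $x\in E'^\perp$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:zono}
Let $A\subset\R^n$ be compact, and let $v_1,\dots,v_r\in\R^n$. Then
\[
\lambda_n\Bigl(A+\sum_{i=1}^r[0,v_i]\Bigr)\le\sum_{I\subset[r]}\Bigl|\bigwedge_{i\in I}v_i\Bigr|\;\beta_{\spn(v_i:\,i\in I)}(A),
\]
where the empty wedge product has norm one.
\end{proposition}

\begin{proof}
We show by induction on $r$ that, for every subspace $E$,
\[
\beta_E\Bigl(A+\sum_{i=1}^r[0,v_i]\Bigr)\le\sum_{I\subset[r]}\Bigl|\bigwedge_{i\in I}\pi_Ev_i\Bigr|\;\beta_{E+\spn(v_i:\,i\in I)}(A).
\]
The case $r=0$ is trivial. For the inductive step, apply Lemma~\ref{lem:segment} to the set $A+\sum_{i<r}[0,v_i]$ and the vector $v_r$. Then apply the induction hypothesis to the subspaces $E$ and $E+\R v_r$. The first gives the terms with $r\notin I$. The second gives those with $r\in I$, because for $I\subset[r-1]$,
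\[
|\pi_Ev_r|\;\Bigl|\bigwedge_{i\in I}\pi_{E+\R v_r}v_i\Bigr|=\Bigl|\bigwedge_{i\in I\cup\{r\}}\pi_Ev_i\Bigr|.
\]
The proposition is the case $E=\{0\}$.
\end{proof}

\subsection{The cube and its image}

Fix $\rho>0$, and put $L_r=\lceil\sqrt{2\pi}\,r/\rho\rceil$ and $Q_r=[-\pi/L_r,\pi/L_r]^r$.

\begin{lemma}\label{lem:image}
If $A$ is admissible and $\omega\in\Tube(A,\rho)$, then
\[
\Prob\bigl(W_r(Q_r)\cap A\ne\emptyset\ \big|\ \omega_\emptyset=\omega\bigr)\to1\qquad\text{as }r\to\infty .
\]
\end{lemma}

\begin{proof}
Write $\omega_i$ for $\omega_{\{i\}}$. For $\tau\in Q_r$, the point $s(\tau)=(\arctan\tau_i)_{i\le r}$ also lies in $Q_r$, and
\[
W_r(s(\tau))=c(\tau)\Bigl(\omega+\sum_i\tau_i\omega_i+R(\tau)\Bigr),\qquad R(\tau)=\sum_{|\sigma|\ge2}\omega_\sigma\prod_{i\in\sigma}\tau_i,
\]
where $c(\tau)=\prod_i(1+\tau_i^2)^{-1/2}$. Since $|\tau_i|=O(1/r)$, we have $c(\tau)=1-O(1/r)$ uniformly on $Q_r$. The remainder $R$ is independent of the $\omega_i$. For fixed $\tau$, it has the law of $\sqrt{v(\tau)}\,\omega_1$, where, again uniformly,
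\[
v(\tau)=\prod_i(1+\tau_i^2)-1-\sum_i\tau_i^2=O(r^{-2}).
\]

For $h\in H$ with $|h|<\rho$, let $\hat h$ be the associated measurable linear functional on $X$, and set
\[
\tau_i^h=\sqrt{\pi/2}\;r^{-1}\,|h|\,\sgn\hat h(\omega_i).
\]
As $\pi/L_r\sim\sqrt{\pi/2}\,\rho/r$, the vector $\tau^h$ lies in $Q_r$ for large $r$. We have $|h|\,\E[\omega_1\sgn\hat h(\omega_1)]=\sqrt{2/\pi}\,h$. The law of large numbers in $X$ therefore gives $\sum_i\tau^h_i\omega_i\to h$, and so $W_r(s(\tau^h))\to\omega+h$ in probability.

Now choose $h$ with $|h|<\rho$ and $\omega+h\in A$. If $A$ is open, the proof is complete.

Suppose instead that $X=\R^n$. Each coordinate of $R(\tau)$ is affine in each $\tau_i$, so its modulus on $Q_r$ is largest at one of the $2^r$ vertices. The values at the vertices are centered Gaussian variables of variance $O(r^{-2})$. Hence $\E\sup_{Q_r}|R|=O(r^{-1/2})$.

Take a simplex $\Sigma$ having $h$ in its interior, with vertices $h_0,\dots,h_n$ of norm less than $\rho$. For $y=\sum_kt_kh_k\in\Sigma$, in barycentric coordinates, put $\tau(y)=\sum_kt_k\tau^{h_k}$. This lies in $Q_r$ for large $r$. The continuous maps $y\mapsto W_r(s(\tau(y)))-\omega$ converge to the identity uniformly on $\Sigma$, in probability. By Brouwer's fixed point theorem, a continuous map on $\Sigma$ that is within $\dist(h,\partial\Sigma)$ of the identity takes the value $h$. Thus $\omega+h\in W_r(Q_r)$ with probability tending to one.
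\end{proof}

\section{Two tube inequalities}\label{sec:main}

We can now prove the main result.

\begin{theorem}\label{thm:main}
For every compact set $A\subset\R^n$ and every $\rho>0$,
\[
\lambda_n(\Tube(A,\rho))\le\sum_{j=0}^n\kappa_{n-j}\,\rho^{n-j}\,V_j(A).
\]
Equality holds when $A$ is convex. If the inequality holds for all compact sets with constants $c_j$ in place of $\kappa_{n-j}$, then $c_j\ge\kappa_{n-j}$ for every $j$.
\end{theorem}

\begin{proof}
Put $v_i=\sqrt{2\pi}\,\rho\,g_i/r$ and $Z_r=\sum_{i=1}^r[-v_i/2,v_i/2]$. By the law of large numbers, the support function of $Z_r$ satisfies
\[
\frac{\sqrt{2\pi}\,\rho}{2r}\sum_{i=1}^r|\langle g_i,\theta\rangle|\longrightarrow\rho\,|\theta|
\]
almost surely, for all $\theta$ in a countable dense set. For support functions, this implies uniform convergence on the unit sphere. (This is a special case of the law of large numbers for random sets \cite{AV}.) Hence, almost surely, each point of $\Tube(A,\rho)$ lies in $A+Z_r$ for all large $r$. Fatou's lemma gives
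\[
\lambda_n(\Tube(A,\rho))\le\liminf_{r\to\infty}\E\,\lambda_n(A+Z_r).
\]
The set $Z_r$ is a translate of $\sum_i[0,v_i]$. By Proposition~\ref{prop:zono} and \eqref{eq:gaussV},
\[
\E\,\lambda_n(A+Z_r)\le\sum_{j=0}^n\binom rj\Bigl(\frac{\sqrt{2\pi}\,\rho}{r}\Bigr)^j(2\pi)^{-j/2}\,j!\,\kappa_j\,V_{n-j}(A)\le\sum_{j=0}^n\kappa_j\,\rho^j\,V_{n-j}(A),
\]
which proves the inequality.

For convex $A$ we have $V_j=\cL_j$, and equality is \eqref{eq:steiner}. For the last assertion, let $A$ be a $j$-dimensional ball whose radius tends to infinity. The terms of index greater than $j$ vanish, and the term of index $j$ dominates the others on both sides.
\end{proof}

The Gaussian inequality uses the same two observations, with the field \eqref{eq:field} in the role of the segments.

\begin{theorem}\label{thm:wiener}
Let $(X,H,\mu)$ be an abstract Wiener space, and let $A\subset X$ be admissible. For every $\rho>0$,
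\[
\mu(\Tube(A,\rho))\le\sum_{j=0}^\infty\frac{\rho^j}{j!}\,\cV_j(A).
\]
\end{theorem}

\begin{proof}
The tube is open, hence measurable. By Lemma~\ref{lem:image} and Fatou's lemma,
\[
\mu(\Tube(A,\rho))\le\liminf_{r\to\infty}\Prob\bigl(W_r(Q_r)\cap A\ne\emptyset\bigr).
\]
For large $r$, Corollary~\ref{cor:torus} applies with $L=L_r$. The choice of $L_r$ gives
\[
\binom rjL_r^{-j}\le\frac{\rho^j}{j!}\,(2\pi)^{-j/2},
\]
and the theorem follows from the definition of $\cV_j$.
\end{proof}

\begin{remark}
For the half-space $A=\{x_1<0\}$, we have $\cV_0=1/2$ and $\cV_1=(2\pi)^{-1/2}$. These are the first two Taylor coefficients of $\mu(\Tube(A,\rho))$. The inequality is nevertheless strict, so Theorem~\ref{thm:wiener}, unlike Theorem~\ref{thm:main}, is not an identity for convex sets. We have not obtained a spherical or Gaussian inequality with equality for all convex cones.
\end{remark}

\section{Applications}\label{sec:app}

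\subsection{Definable sets}

We say that a set has \emph{codimension at least $k$} if it is a countable union of $C^1$ submanifolds of dimension at most $n-k$. Almost every affine subspace of dimension less than $k$ misses such a set.

\begin{cor}\label{cor:ball}
Let $A\subset\R^n$ be closed, of codimension at least $k$, and let $x$ be uniformly distributed in a ball $B(p,\sigma)$. Suppose that almost every $j$-dimensional affine subspace meets $A\cap\overline B(p,\sigma+\rho)$ in at most $N_j$ components. With $t=\rho/\sigma$,
\begin{equation}\label{eq:ball}
\Prob\bigl(\dist(x,A)<\rho\bigr)\le\sum_{j=k}^n\binom nj N_j\,t^j(1+t)^{n-j}.
\end{equation}
If $N_j\le K\Delta^j$ for all $j\ge k$, the right-hand side is at most
\begin{equation}\label{eq:ball2}
K\binom nk(\Delta t)^k\bigl(1+(\Delta+1)t\bigr)^{n-k}.
\end{equation}
\end{cor}

\begin{proof}
Put $A'=A\cap\overline B(p,\sigma+\rho)$. By \eqref{eq:Vj},
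\[
\kappa_jV_{n-j}(A')\le\binom nj\kappa_nN_j(\sigma+\rho)^{n-j},
\]
and the left-hand side vanishes for $j<k$. Apply Theorem~\ref{thm:main} to $A'$ and divide by $\kappa_n\sigma^n$. For \eqref{eq:ball2}, use $\binom n{k+i}\le\binom nk\binom{n-k}i$.
\end{proof}

For a set definable in an o-minimal structure, the $N_j$ are finite and can be chosen independently of the ball. Corollary~\ref{cor:ball} is therefore the definable extension of the bounds of \cite{BL}.

It also improves those bounds. For a real algebraic set defined in degree $d$, the proof of Milnor's theorem \cite[Theorem 2]{Milnor} bounds the Betti numbers of its intersection with a ball of $\R^j$ by $d(2d-1)^{j-1}$. Thus one may take $N_j=(2d)^j$ in \eqref{eq:ball}. The affine estimate of \cite{BL} is the same sum with $4(4d)^j$ in place of $N_j$.

We next consider Pfaffian sets. A \emph{Pfaffian chain} of order $q$ and degree $\alpha\ge1$ on $\R^n$ consists of analytic functions $\psi_1,\dots,\psi_q$ such that each partial derivative of $\psi_l$ is a polynomial of degree at most $\alpha$ in $x,\psi_1,\dots,\psi_l$. A \emph{Pfaffian variety of format $(q,D)$} is the common zero set of finitely many polynomials of degree at most $\beta$ in $x,\psi_1,\dots,\psi_q$, where $\beta\ge2$ and $\alpha+\beta\le D$. By Khovanskii's theory, in the form given in \cite[Corollary 3.3]{GV}, such a variety in $\R^j$ has at most
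\begin{equation}\label{eq:khov}
2^{q^2+1}(2jD)^q(2D)^j
\end{equation}
components. (We have rounded the published bound upward.)

\begin{cor}\label{cor:pfaff}
Let $A\subset\R^n$ be a Pfaffian variety of format $(q,D)$ and codimension at least $k\ge1$, with arbitrary singularities. There is a constant $K$, depending only on $q$ and $D$, such that \eqref{eq:ball2} bounds the probability in \eqref{eq:ball} with $\Delta=2eD$, and
\[
\gamma_n(\Tube(A,\rho))\le K\,(120D\rho)^k\qquad\text{for all }\rho>0 .
\]
\end{cor}

\begin{proof}
A $j$-dimensional section of the intersection of $A$ with a closed ball is the projection of a Pfaffian variety of format $(q,D)$ in $\R^{j+1}$. The first assertion follows from \eqref{eq:khov} and $(j+1)^q\le q!\,e^{j+1}$.

For the second, we estimate the Gaussian variations. Let $j<k$, and let $c_\sigma(s)$ be the coefficient of $\omega_\sigma$ in $W_j(s)$. At each $s$, some $c_\sigma(s)$ is nonzero. Fix $\sigma$ and condition on the other vectors. The values of $\omega_\sigma$ for which $W_j(s)\in A$ at some $s$ with $c_\sigma(s)\ne0$ form a countable union of $C^1$ images of manifolds of dimension at most $n-k+j<n$. This is a null set, so $\cV_j(A)=0$.

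For $j\ge k$, cover $\T^j$ by the $2^j$ charts $u_i=\tan((s_i-a_i)/2)$, with $a_i\in\{0,\pi\}$. In each chart $W_j=w\,P(u)$, where $w=\prod_i(1+u_i^2)^{-1}$ and $P$ is a vector of polynomials of degree at most $2j$. As polynomials in $(u,w)$, the functions $W_j$ and $\partial_iw$ have degree at most $2j+1$, and $\partial_iW_j$ has degree at most $4j+1$. Hence $w,\psi_1\circ W_j,\dots,\psi_q\circ W_j$ is a Pfaffian chain on $\R^j$ of degree at most $(3\alpha+5)j$. The equations of $W_j^{-1}(A)$ have degree at most $3j\beta$. In each chart, $W_j^{-1}(A)$ is thus a Pfaffian variety of format $(q+1,5jD)$.

Using \eqref{eq:khov}, together with $j^j\le e^jj!$ and $j^{2q+2}\le(2q+2)!\,e^j$, we obtain
\[
b_0\bigl(W_j^{-1}(A)\bigr)\le K'\,j!\,(20e^2D)^j,
\]
where $K'\ge1$ depends only on $q$ and $D$. Since $20e^2/\sqrt{2\pi}<60$, Theorem~\ref{thm:wiener} gives
\[
\gamma_n(\Tube(A,\rho))\le K'\sum_{j\ge k}(60D\rho)^j .
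\]
If $120D\rho\le1$, this is at most $2K'(60D\rho)^k$. Otherwise the asserted bound exceeds one for $K\ge2K'$.
\end{proof}

\subsection{Suprema of Gaussian fields}

For linear fields on convex sets, the next inequality is an identity due to Tsirelson \cite{Tsirelson}; see also Vitale \cite{Vitale}. To reach general fields, we embed the parameter space by independent copies of the field, as in \cite{AT,KTA}.

\begin{theorem}\label{thm:sup}
Let $f$ be a centered Gaussian field with continuous paths on a compact metric space $M$. For every $t\ge0$,
\begin{equation}\label{eq:mgf}
\E\exp\sup_{x\in M}\Bigl(tf(x)-\frac{t^2}2\Var f(x)\Bigr)\le\sum_{j\ge0}\Bigl(\frac t{\sqrt{2\pi}}\Bigr)^jV_j(f).
\end{equation}
If $f$ has unit variance, and $\phi,\Phi$ are the standard normal density and distribution function, then for all $u,a\ge0$,
\begin{equation}\label{eq:tail}
\Prob\Bigl(\sup_Mf>u\Bigr)\le\frac1{\Phi(a)}\sum_{j\ge0}(2\pi)^{-j/2}\,V_j(f)\int_u^\infty(y+a)^j\phi(y)\,dy .
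\end{equation}
\end{theorem}

\begin{proof}
Let $A\subset\R^r$ be compact. Integrate Theorem~\ref{thm:main} against the density $2\pi\rho e^{-\pi\rho^2}$, under which each $\kappa_j\rho^j$ has mean one. This gives $\int e^{-\pi\dist(y,A)^2}dy\le\sum_jV_j(A)$. Replacing $A$ by $tA/\sqrt{2\pi}$ and expanding the square, we get, for a standard Gaussian vector $g$,
\begin{equation}\label{eq:wills}
\E\exp\sup_{z\in A}\Bigl(t\langle g,z\rangle-\frac{t^2}2|z|^2\Bigr)\le\sum_{j=0}^r\Bigl(\frac t{\sqrt{2\pi}}\Bigr)^jV_j(A).
\end{equation}

Apply this to the random set $A_r=r^{-1/2}F_r(M)$. The projection of $F_r$ onto any fixed $j$-dimensional subspace has the law of $F_j$. Each section of $F_r(M)$ by a fiber of this projection is a continuous image of the corresponding level set in $M$. By \eqref{eq:Vj} and \eqref{eq:wedge},
\[
\E\,V_j(A_r)\le r^{-j/2}\binom rj\frac{\kappa_r}{\kappa_j\kappa_{r-j}}\int_{\R^j}\E\,b_0\bigl(F_j^{-1}(y)\bigr)\,dy\le V_j(f).
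\]
Fix a finite set $S\subset M$. Restricted to the points $r^{-1/2}F_r(x)$, $x\in S$, the left-hand side of \eqref{eq:wills} is a continuous function of their Gram matrix. This matrix converges almost surely to the covariance matrix of $f$ on $S$. Fatou's lemma gives \eqref{eq:mgf} with the supremum taken over $S$, and we let $S$ increase to a dense set.

For \eqref{eq:tail}, it again suffices to consider a finite $S$, and we may discard repeated variables. We use an observation of Ylvisaker \cite{Ylvisaker}. If $\varrho$ is the correlation function of $f$, then $\max_Sf$ has density $G\phi$, where
\[
G(y)=\sum_{x\in S}\Prob\bigl(f(x')-\varrho(x,x')f(x)\le(1-\varrho(x,x'))\,y\ \text{ for all }x'\in S\bigr)
\]
is nondecreasing. For $t=y+a$ with $y\ge0$, it follows that
\[
\E\exp\Bigl(t\max_Sf-\frac{t^2}2\Bigr)=\int G(t+z)\phi(z)\,dz\ge\Phi(a)\,G(y).
\]
Bound the left-hand side by \eqref{eq:mgf}, multiply by $\phi(y)$, and integrate over $y>u$.
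\end{proof}

\begin{remark}
Suppose that $M$ is an $m$-dimensional manifold of positive induced volume, that $f$ is $C^1$, and that its variations are finite. With $a=\sqrt u$, the right-hand side of \eqref{eq:tail} is asymptotic to $(2\pi)^{-m/2}V_m(f)u^{m-1}\phi(u)$. This is the leading term of the expected Euler characteristic approximation \cite{AT}, here obtained from a bound valid at every level $u\ge0$.
\end{remark}

\subsection{Covering numbers}

Let $N(A,\varepsilon)$ be the smallest size of an $\varepsilon$-net of $A$. Open balls of radius $\varepsilon/2$ centered at $\varepsilon$-separated points are disjoint. For compact $A$, Theorem~\ref{thm:main} therefore gives an explicit form of Vitushkin's entropy bound:
\[
N(A,\varepsilon)\le\sum_{j=0}^n\frac{\kappa_{n-j}}{\kappa_n}\Bigl(\frac2\varepsilon\Bigr)^jV_j(A).
\]

Following \cite{ZK}, call a set $A\subset\R^n$ \emph{$(K,m)$-regular} if almost every affine subspace of codimension at most $m$ meets it in at most $K$ path components, and almost every affine subspace of larger codimension misses it. For such sets in the unit ball, Zhang and Kileel prove
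\[
N(A,\varepsilon)\le2K\bigl(2mn^{3/2}/\varepsilon\bigr)^m,
\]
and they conjecture that the covering number can be as large as a constant times $n^m$. Wang and Li \cite{WL} avoid the ambient dimension for one particular polynomially parametrized set.

Gaussian sections remove it for all regular sets. The proof combines Lemma~\ref{lem:cut} with Dudley's sampling argument \cite{Dudley}, and requires no measurability of $A$.

\begin{theorem}\label{thm:cover}
Let $K,m\ge1$, and let $A$ be a $(K,m)$-regular subset of the unit ball of $\R^n$. For $0<\varepsilon\le1$,
\[
N(A,\varepsilon)\le K^2\Bigl(\frac{78}\varepsilon\log\frac{39}\varepsilon\Bigr)^m .
\]
In particular, for fixed $K$, $m$ and $\varepsilon$, the covering number is bounded independently of $n$, and the conjecture of \cite{ZK} is false.
\end{theorem}

\begin{proof}
Take an $\varepsilon$-separated set of $N$ points of $A$, and put $y=m^{-1}\log N$. It suffices to bound $N$, and we may assume $y\ge1$. Let $r=\lceil4\pi\varepsilon^{-1}\log N\rceil$, so that $m\le r\le14my/\varepsilon$.

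Consider the hyperplanes $H_i=\{x:\langle g_i,x\rangle=\xi_i\}$, $i\le r$, where the $\xi_i$ are further independent standard normal variables. Each separates two points $x,x'$ strictly with probability $\theta/\pi$, where $\theta$ is the angle between $(x,1)$ and $(x',1)$. In the unit ball, $\sin\theta\ge|x-x'|/2$. The probability that some pair of our points is separated by none of the hyperplanes is thus at most $\binom N2e^{-r\varepsilon/2\pi}<1$.

Almost surely, every intersection of some of the $H_i$ avoids the exceptional null sets in the definition of regularity. Fix a realization with this property in which all pairs are separated. Applying Lemma~\ref{lem:cut} to the two closed half-spaces $H_i^\pm$, for each $i$ in turn, gives
\[
N\le\sum_{\eta\in\{+,-\}^r}b_0\Bigl(A\cap\bigcap_{i\le r}H_i^{\eta_i}\Bigr)\le\sum_{I\subset[r]}b_0\Bigl(A\cap\bigcap_{i\in I}H_i\Bigr)\le K\sum_{j\le m}\binom rj\le K\Bigl(\frac{er}m\Bigr)^m .
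\]
Here we used that the number of components is at most the number of path components.

With $b=m^{-1}\log K$ and $c=\log(39/\varepsilon)$, this implies $y\le b+c+\log y$. Since $\log y\le y/2$, we first get $y\le2(b+c)\le2c(1+b)$, and hence $\log y\le\log(2c)+b$. Substituting back gives $y\le2b+c+\log(2c)$, which is the required bound.
\end{proof}

An $m$-dimensional ball, and a set of $K$ orthonormal vectors, show that the resulting bound on $\log N(A,\varepsilon)$ has the right order, namely $m\log(1/\varepsilon)+\log K$, for $\varepsilon\le1/2$. We have not tried to optimize the logarithmic factor or the power of $K$.

\begin{thebibliography}{99}\small

\bibitem{AT} Adler, R. J. and Taylor, J. E. (2007). \emph{Random Fields and Geometry}. Springer, New York.

\bibitem{AV} Artstein, Z. and Vitale, R. A. (1975). A strong law of large numbers for random compact sets. \emph{Ann. Probab.} \textbf{3} 879--882.

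\bibitem{BL} Basu, S. and Lerario, A. (2023). Hausdorff approximations and volume of tubes of singular algebraic sets. \emph{Math. Ann.} \textbf{387} 79--109.

\bibitem{BCL} B\"urgisser, P., Cucker, F. and Lotz, M. (2008). The probability that a slightly perturbed numerical analysis problem is difficult. \emph{Math. Comp.} \textbf{77} 1559--1583.

\bibitem{Dudley} Dudley, R. M. (1978). Central limit theorems for empirical measures. \emph{Ann. Probab.} \textbf{6} 899--929.

\bibitem{Federer} Federer, H. (1959). Curvature measures. \emph{Trans. Amer. Math. Soc.} \textbf{93} 418--491.

\bibitem{FY} Friedland, O. and Yomdin, Y. (2014). Vitushkin-type theorems. In \emph{Geometric Aspects of Functional Analysis}. Lecture Notes in Math. \textbf{2116}. Springer, Cham.

\bibitem{GV} Gabrielov, A. and Vorobjov, N. (2004). Complexity of computations with Pfaffian and Noetherian functions. In \emph{Normal Forms, Bifurcations and Finiteness Problems in Differential Equations} 211--250. Kluwer, Dordrecht.

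\bibitem{Hotelling} Hotelling, H. (1939). Tubes and spheres in $n$-spaces, and a class of statistical problems. \emph{Amer. J. Math.} \textbf{61} 440--460.

\bibitem{Ivanov} Ivanov, L. D. (1975). \emph{Variations of Sets and Functions}. Nauka, Moscow.

\bibitem{JS} Johnstone, I. and Siegmund, D. (1989). On Hotelling's formula for the volume of tubes and Naiman's inequality. \emph{Ann. Statist.} \textbf{17} 184--194.

\bibitem{KTA} Krishnan, S. R., Taylor, J. E. and Adler, R. J. (2017). The intrinsic geometry of some random manifolds. \emph{Electron. Commun. Probab.} \textbf{22}.

\bibitem{LL} Lezeau, P. and Lotz, M. (2026). Tubular neighbourhoods of Pfaffian sets and applications to neural networks. arXiv:2607.08370.

\bibitem{Lotz} Lotz, M. (2015). On the volume of tubular neighborhoods of real algebraic varieties. \emph{Proc. Amer. Math. Soc.} \textbf{143} 1875--1889.

\bibitem{Milnor} Milnor, J. (1964). On the Betti numbers of real varieties. \emph{Proc. Amer. Math. Soc.} \textbf{15} 275--280.

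\bibitem{Naiman} Naiman, D. Q. (1986). Conservative confidence bands in curvilinear regression. \emph{Ann. Statist.} \textbf{14} 896--906.

\bibitem{Schneider} Schneider, R. (2014). \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed. Cambridge Univ. Press, Cambridge.

\bibitem{Nagy} Sz.-Nagy, B. (1959). \"Uber Parallelmengen nichtkonvexer ebener Bereiche. \emph{Acta Sci. Math. (Szeged)} \textbf{20} 36--47.

\bibitem{TV} Taylor, J. E. and Vadlamani, S. (2013). Random fields and the geometry of Wiener space. \emph{Ann. Probab.} \textbf{41} 2724--2754.

\bibitem{Tsirelson} Tsirelson, B. S. (1985). A geometric approach to maximum likelihood estimation for infinite-dimensional Gaussian location. II. \emph{Theory Probab. Appl.} \textbf{30} 820--828.

\bibitem{Vitale} Vitale, R. A. (1996). The Wills functional and Gaussian processes. \emph{Ann. Probab.} \textbf{24} 2172--2178.

\bibitem{Vitushkin} Vitushkin, A. G. (1955). \emph{On Multidimensional Variations}. Gostekhizdat, Moscow.

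\bibitem{WL} Wang, X. and Li, Z. (2026). Sharp Hellinger risk of the multivariate Gaussian NPMLE. arXiv:2611.31728.

\bibitem{Warren} Warren, H. E. (1968). Lower bounds for approximation by nonlinear manifolds. \emph{Trans. Amer. Math. Soc.} \textbf{133} 167--178.

\bibitem{Weyl} Weyl, H. (1939). On the volume of tubes. \emph{Amer. J. Math.} \textbf{61} 461--472.

\bibitem{Ylvisaker} Ylvisaker, N. D. (1965). The expected number of zeros of a stationary Gaussian process. \emph{Ann. Math. Statist.} \textbf{36} 1043--1046.

\bibitem{YC} Yomdin, Y. and Comte, G. (2004). \emph{Tame Geometry with Application in Smooth Analysis}. Lecture Notes in Math. \textbf{1834}. Springer, Berlin.

\bibitem{ZK} Zhang, Y. and Kileel, J. Covering number of real algebraic varieties and beyond: Improved bounds and applications. arXiv:2311.05116.

\end{thebibliography}
\end{document}
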